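\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\bbN}{{\mathbb N}}
\newcommand{\Zp}{{\mathbb Z}_p}
\newcommand{\Qp}{{\mathbb Q}_p}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Can}{C^{an}}
\DeclareMathOperator{\fdim}{fdim}
\DeclareMathOperator{\lead}{lead}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title{Canonical dimension is a linear topological invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a $p$-adic Lie group. We prove that the canonical dimension of an admissible locally analytic $G$-representation depends only on its underlying locally convex space. It is the least $d$ for which this space is a quotient of a countable sum of copies of $\Can(\Zp^d)$. The locally analytic vectors in an admissible Banach representation of dimension $d\geq 1$ form a space isomorphic to $\Can(\Zp^d)$. As an application, we bound the dimensions of all admissible representations in the coherent cohomology of partially proper rigid spaces, and we determine them on every level of Drinfeld's tower.
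\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $L$ be a finite extension of $\Qp$ and let $G$ be a locally $L$-analytic group. An admissible locally analytic representation $V$ of $G$ has a canonical, or Gelfand--Kirillov, dimension $\dim V$. It is defined through the vanishing of Ext groups over a distribution algebra \cite{ST03}, \cite{SchAUS}.

\vskip5pt

This number and its analogues for Banach and mod $p$ representations control flatness and non-vanishing statements in the $p$-adic Langlands programme \cite{GN}, \cite{BHHMS}. General lower bounds are proved in \cite{AW}, \cite{SchDIM}, \cite{AJ}. For Banach representations with an infinitesimal character there is an upper bound \cite{DPS}, made sharp for $\GL_2$ in \cite{Sor}, \cite{ZH}. Computing the dimension of a given representation has required detailed knowledge of the action. Schmidt and Strauch \cite{SS} treat principal series, line bundles on Drinfeld's space and the unitary principal series of $\GL_2(\Qp)$ by reducing to highest weight modules. Li, Su and Wu \cite{LSW} treat certain representations of quaternion units by placing them in completed cohomology.

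\vskip5pt

One thinks of $\dim V$ as the number of variables of the functions on which $V$ is realized. In this paper we show that this is literally true, for every group and every admissible representation. Our main result (Thm.~\ref{thm-main}) says that $\dim V\leq d$ if and only if there is a continuous linear surjection
$$\bigoplus_{\bbN}\Can(\Zp^d,K)\longrightarrow V .$$
No equivariance is imposed. Thus {\it the dimension can be read off from the topological vector space $V$, without knowing the action or even the group}. It cannot increase on passing to an admissible subquotient, even one which is a representation of an unrelated group.

\vskip5pt

For the representations of greatest arithmetic interest there is a converse: the dimension determines the space. If $\Pi$ is an admissible Banach representation of dimension $d\geq1$, we construct an isomorphism $\Pi\simeq C(\Zp^d,K)$ which identifies $\Pi^{an}$ with $\Can(\Zp^d,K)$. We also characterize the strongly admissible representations whose space is $\Can(\Zp^d,K)$.

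\vskip5pt

As an application, let $\cF$ be a coherent sheaf on a partially proper rigid space $X$. Every coadmissible module occurring in $H^i(X,\cF)$ has dimension at most $\dim\supp\cF$. If $X$ is Stein and $\cF(X)$ is coadmissible, its dimension equals $\dim\supp\cF$. For line bundles on Drinfeld's space of dimension $d$, the dimension is expressed in \cite{SS} through Goldie rank polynomials. We find that it equals $d$. So does the dimension of every coadmissible subquotient of positive dimension in the sections of any equivariant vector bundle on any Drinfeld covering. We do not prove that these spaces of sections are themselves coadmissible. Nor do we settle the question in \cite{DPS} on the optimal bound in the presence of an infinitesimal character.

\vskip5pt

The topological invariant that we use is a non-archimedean form of the functional dimension of Kolmogorov and Gelfand \cite{Kol}, \cite{GV}, which distinguishes spaces of holomorphic functions in different numbers of variables. Our isomorphism theorems are modelled on those of Mityagin--Henkin \cite{MH} and Vogt \cite{Vogt} over the complex numbers. The link with homological algebra is a division algorithm of Grauert--Hironaka type in the distribution algebra, which remains valid when the radius is slightly increased. For overconvergent Gr\"obner bases in commutative Tate algebras see \cite{CVV}.

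\vskip5pt

The paper is organized as follows. Section 2 introduces functional dimension. In section 3 we construct orthogonal bases for the Banach completions of a coadmissible module, and in section 4 we deduce the main theorem. Section 5 contains the isomorphism theorems. Section 6 treats rigid spaces, and section 7 returns to $\GL_2(\Qp)$.

\vskip12pt

{\it Notation and conventions:} The coefficient field $K\subset{\mathbb C}_p$ is a complete, discretely valued extension of $L$. Its ring of integers is $o$, with uniformizer $\pi$ and residue field $\kappa$. Seminorms are non-archimedean and $\bbN$ contains $0$. A subquotient of a locally convex space is a quotient of a closed subspace by a closed subspace. We write $V'$ for the strong dual of $V$, and $f\asymp g$ if $f/g$ is eventually bounded above and below by positive constants. The grade of a module $M$ over a ring $R$ is $j_R(M)=\min\{i:\Ext^i_R(M,R)\neq0\}$. If $D^L(H)$ is the locally $L$-analytic distribution algebra of a compact open subgroup $H\subseteq G$ and $M\neq 0$ is coadmissible, then
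$$\dim M:=\dim_LG-j_{D^L(H)}(M).$$
This is independent of $H$. For admissible $V$ we put $\dim V:=\dim V'$.

\section{Lattices and functional dimension}

In this section we define the functional dimension of a Fr\'echet space and compute it for power series spaces. For open lattices $U,U'$ in a $K$-Fr\'echet space $E$ we put
$$\ell(U',U;n):={\rm length}_o\,\big((U'+\pi^nU)/\pi^nU\big)\in\bbN\cup\{\infty\}.$$
This number can only increase if $U'$ is enlarged or $U$ is shrunk. It is unchanged if both are multiplied by the same nonzero scalar.

\begin{dfn}
The {\it functional dimension} $\fdim E$ is the least integer $d\geq0$ such that for every $U$ there is a $U'$ with $\ell(U',U;n)=O(n^{d+1})$. If there is no such integer, then $\fdim E=\infty$.
\end{dfn}

\begin{lemma}\label{lem-perm}
The condition $\fdim\leq d$ is stable under closed subspaces, Hausdorff quotients and countable products.
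\end{lemma}

\begin{proof}
It suffices to let $U$ run through a basis of neighbourhoods of zero. The module defining $\ell$ is $U'/(U'\cap\pi^nU)$. If we intersect $U$ and $U'$ with a closed subspace, it is replaced by a submodule. If we take their images in a quotient space, it is replaced by a quotient module. In a product, a basic open lattice involves only finitely many factors, and $\ell$ is additive in these.
\end{proof}

A {\it weight} on a set $I$ is a function $a:I\to\bbN$ such that $N_a(t):=\#\{i:a_i\leq t\}$ is finite for all $t$. For $0<r<1$ let $c_0(a,r)$ be the Banach space of all $x\in K^I$ with $|x_i|r^{a_i}\to0$, normed by $\|x\|_r=\max_i|x_i|r^{a_i}$. Its unit vectors are denoted by $e_i$. We have the Fr\'echet space
$$\Lambda(a):=\bigcap_{r<1}c_0(a,r).$$
For the weight $\alpha\mapsto|\alpha|$ on $\bbN^d$ we call it $\Lambda_d$. This is the space of rigid analytic functions on the open unit polydisc of dimension $d$. By Amice's theorem \cite{Amice} it is the strong dual of $\Can(\Zp^d,K)$.

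\begin{lemma}\label{lem-est}
{\rm (i)} For every open lattice $U\subset\Lambda(a)$ there are $U'$ and $C>0$ such that $\ell(U',U;n)\leq nN_a(Cn)$ for all $n$.

{\rm (ii)} Let $\varphi:E\to c_0(a,r)$ be continuous and linear, and let $U$ be the preimage of the unit ball. Suppose there are $y_i\in E$ with $\varphi(y_i)=e_i$, such that each continuous seminorm $q$ satisfies $q(y_i)\leq C_q^{1+a_i}$ for some constant $C_q$. Then for every $U'$ there is $c>0$ such that
$$\ell(U',U;n)\geq\tfrac n2\,N_a(cn)\quad\text{for large }n.$$
\end{lemma}

\begin{proof}
Let $B_r$ be the unit ball of $c_0(a,r)$. The module $c_0(a,r)/\pi^nB_r$ is the direct sum of the images of the lines $Ke_i$.

(i) We may assume $U=B_r\cap\Lambda(a)$. Take $U'=B_s\cap\Lambda(a)$ with $r<s<1$. The image of $B_s$ in the $i$-th summand has length at most $n$, and it is zero if $(r/s)^{a_i}\leq|\pi|^n$.

(ii) Choose positive integers $c_1,c_2$ with $\pi^{c_1(1+a_i)}y_i\in U'$ for all $i$ and $r\geq|\pi|^{c_2}$. The image of $\pi^{c_1(1+a_i)}y_i$ generates a submodule of the $i$-th summand of length at least $n-c_1-(c_1+c_2)a_i$. This is at least $n/2$ if $n\geq4c_1$ and $a_i\leq n/(4c_1+4c_2)$.
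\end{proof}

\begin{lemma}\label{lem-reindex}
Suppose $N_a(t)\asymp t^d$ with $d\in\bbN$. Then $\fdim\Lambda(a)=d$. If $d\geq1$, there is a bijection $I\simeq\bbN^d$ which induces an isomorphism $\Lambda(a)\simeq\Lambda_d$.
\end{lemma}

\begin{proof}
The first assertion follows from Lem.~\ref{lem-est}, with $y_i=e_i$ in (ii). For the second, enumerate $I$ and $\bbN^d$ by increasing weight. In both sets the $j$-th weight is $\asymp j^{1/d}$. Hence the two families of norms are equivalent.
\end{proof}

\section{Leading terms and orthogonal bases}

In this section we show that the completions of a coadmissible module at nearby radii have a common orthogonal basis, and that the growth of this basis computes the grade.

\vskip5pt

We fix a uniform open subgroup $H\subseteq G$ which satisfies condition (L) of \cite[\S4]{SchAUS}. Such subgroups exist by loc.cit. Let $D$ be the distribution algebra of $H$ {\it viewed as a $\Qp$-analytic group}. Let $h_1,\dots,h_m$ be an ordered basis of $H$, and put $b^\alpha=(h_1-1)^{\alpha_1}\cdots(h_m-1)^{\alpha_m}$. A {\it radius} is a number $r\in p^{\mathbb Q}\cap(p^{-1},1)$ for which the series $\log(1+X)$ has a single dominant term. The last condition excludes a discrete set. We use the following facts.

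\begin{itemize}
\item[(a)] The map $(c_\alpha)\mapsto\sum c_\alpha b^\alpha$ identifies $\Lambda_m$ with $D$. For each radius $r$ the norm $\|\cdot\|_r$ is multiplicative and the completion $D_r$ is noetherian. Its graded ring is the commutative polynomial ring $(\gr K)[X_1,\dots,X_m]$ in the symbols of the $h_i-1$, where $\gr K=\kappa[\epsilon^{\pm1}]$. See \cite[\S4]{ST03}.

\item[(b)] The algebra $D^L(H)$ is a quotient of $D$. Its Fr\'echet--Stein structure is given by the corresponding quotients $D^L_r$ of $D_r$. If the variables are suitably indexed as $X_{ij}$, with $i\leq[L:\Qp]$ and $j\leq\dim_LG$, then $\gr D^L_r$ is the quotient of $\gr D_r$ by the elements $X_{ij}^{p^h}-v_iX_{1j}^{p^h}$ with $i\geq2$. Here $v_i\in\kappa$, and $h$ depends on $r$. See \cite[\S5]{SchAUS}. In particular, $\gr D_r^L$ is a complete intersection over $\kappa$ of pure dimension $\dim_LG+1$.

\item[(c)] A coadmissible $D^L(H)$-module $M$ is coadmissible over $D$. As a Fr\'echet space it is the projective limit of the finitely generated modules $M_r=D_r\otimes_DM$, and it has dense image in each of them. Submodules of finitely generated $D_r$-modules are closed. One has $j_{D^L(H)}(M)=\min_rj_{D^L_r}(M_r)$. See \cite[\S\S2, 3, 8]{ST03}.
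\end{itemize}

Fix $k\geq1$ and put $F_r=D_r^k$. An element $f\in F_r$ is given by coefficients $f_{\alpha,i}$ indexed by $J=\bbN^m\times\{1,\dots,k\}$. We give $J$ and its subsets $S$ the weight $|\alpha|$, and write $N_S$, $c_0(S,r)$ and $\Lambda(S)$ accordingly. Thus $F_r=c_0(J,r)$.

We order $J$ lexicographically by $(|\alpha|,\alpha,i)$. Each index has finitely many predecessors, and the order is invariant under translation by $\bbN^m$. For $f\neq0$ let $\lead_r(f)$ be the {\it largest} index with $|f_{\alpha,i}|r^{|\alpha|}=\|f\|_r$. By (a), the symbol of $b^\gamma f$ is $X^\gamma$ times the symbol of $f$. Hence
\begin{equation}\label{eq-lead}
\lead_r(b^\gamma f)=\gamma+\lead_r(f),
\end{equation}
and the two leading coefficients have the same absolute value.

\begin{lemma}\label{lem-div}
Let $R\subseteq F_r$ be a submodule and let $f_1,\dots,f_l\in R$ be nonzero. Let $S$ be the complement in $J$ of $\bigcup_j(\lead_r(f_j)+\bbN^m)$. Then every $g\in F_r$ can be written as $g=u+w$ with $u\in R$, $w\in c_0(S,r)$ and $\|w\|_r\leq\|g\|_r$.
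\end{lemma}

\begin{proof}
Let $g\neq0$. If $\lead_r(g)\in S$, subtract from $g$ its leading term. Otherwise, use (\ref{eq-lead}) to subtract a scalar multiple of some $b^\gamma f_j$ with the same leading term as $g$. In both cases the subtracted element has norm $\|g\|_r$. The difference has smaller norm, or it has the same norm and a smaller leading index. On iterating, the norm therefore drops after finitely many steps. The nonzero norms lie in a discrete subgroup of ${\mathbb R}_{>0}$, so the remainders tend to zero. The subtracted elements of the first kind sum to $w$. Those of the second kind sum to an element $u$ of the closed submodule $R$.
\end{proof}

\begin{lemma}\label{lem-stable}
Let $r<t$ be radii and $0\neq f\in F_t$. Then $\lead_s(f)=\lead_r(f)$ for all radii $s\geq r$ sufficiently close to $r$.
\end{lemma}

\begin{proof}
Let $(\beta,j)=\lead_r(f)$ and consider the ratios $|f_{\alpha,i}/f_{\beta,j}|\,s^{|\alpha|-|\beta|}$. At $s=r$ they are all $\leq1$, and they are $<1$ for $(\alpha,i)>(\beta,j)$. We must show that this persists. The ratios with $|\alpha|\leq|\beta|$ do not increase with $s$. Among the others, all but finitely many are $<1$ at $s=t$, and hence on $[r,t]$. The remaining ones stay $<1$ near $r$ by continuity.
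\end{proof}

\begin{prop}\label{prop-basis}
Let $M$ be coadmissible, let $r<t$ be radii, and let $x_1,\dots,x_k\in M$ generate $M_t$. There are a subset $S\subseteq J$ and a radius $s\in(r,t)$ such that $e_{\alpha,i}\mapsto b^\alpha x_i$ defines isometries
$$c_0(S,s)\simeq M_s\qquad\text{and}\qquad c_0(S,r)\simeq M_r$$
for the quotient norms. If $M_r\neq0$, then $N_S(n)$ is for large $n$ a polynomial of degree $\dim_LG-j_{D^L_r}(M_r)$.
\end{prop}

\begin{proof}
For a radius $\rho\leq t$ let $R_\rho$ be the kernel of the surjection $F_\rho\to M_\rho$. Let $S$ be the complement of $\{\lead_r(f):0\neq f\in R_r\}$. By (\ref{eq-lead}) and Dickson's lemma, there are $f_1,\dots,f_l\in R_r$ with
$$J\setminus S=\bigcup_j(\lead_r(f_j)+\bbN^m).$$
Since $M_r=D_r\otimes_{D_t}M_t$, we have $R_r=D_rR_t$. So $R_t$ is dense in $R_r$. A perturbation of smaller norm does not change a leading index, and we may therefore take $f_j\in R_t$. By Lem.~\ref{lem-stable} there is a radius $s\in(r,t)$ with $\lead_s(f_j)=\lead_r(f_j)$ for all $j$.

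Let $\rho\in\{r,s\}$. Lem.~\ref{lem-div} gives $F_\rho=R_\rho+c_0(S,\rho)$. The sum is direct, because a nonzero element of the intersection would lie in $R_r$ and have its $r$-leading index in $S$. The projection onto $c_0(S,\rho)$ has norm $\leq1$, again by Lem.~\ref{lem-div}. This proves the first assertion.

Suppose $M_r\neq0$. The function $N_S$ is the Hilbert function of a monomial module, so it is eventually a polynomial. Let $e$ be its degree. By the first assertion, $\gr M_r$ is free over $\gr K$ on the monomials indexed by $S$. Division by the symbols of the $f_j$ expresses any other monomial through monomials of smaller index. Hence the monomials of degree $\leq n$ span a free $\gr K$-submodule of $\gr M_r$ of rank $N_S(n)$. The generic fibre of $\gr M_r$ over $\kappa[\epsilon^{\pm1}]$ thus has Krull dimension $e$. As $\gr M_r$ is torsion-free over this ring, it has Krull dimension $e+1$.

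By (b) the ring $\gr D^L_r$ is commutative and Gorenstein. Grade is therefore unchanged on passing to graded modules \cite{Bjork}, and over $\gr D_r^L$ it equals the codimension of the support. We obtain
$$j_{D^L_r}(M_r)=(\dim_LG+1)-(e+1),$$
as required.
\end{proof}

By (c), the maximum over $r$ of the degrees in this proposition equals $\dim M$.

\section{From canonical dimension to functional dimension}

We now prove the main theorem. In the two propositions below, $M$ is a nonzero coadmissible module.

\begin{prop}\label{prop-upper}
If $\dim M\leq d$, then $M$ is isomorphic to a closed subspace of $\Lambda_d^{\bbN}$.
\end{prop}

\begin{proof}
For each radius $r$ with $M_r\neq0$, choose $S$ and $s$ as in Prop.~\ref{prop-basis}. The map $M\to M_r$ factors as
$$M\longrightarrow c_0(S,s)\longrightarrow E_r:=\bigcap_{\rho<s}c_0(S,\rho)\longrightarrow c_0(S,r).$$
Multiply the coordinate of index $(\alpha,i)$ by a scalar of absolute value between $|\pi|s^{|\alpha|}$ and $s^{|\alpha|}$. This identifies $E_r$ with $\Lambda(S)$. By Lem.~\ref{lem-reindex}, the latter space is finite-dimensional or isomorphic to $\Lambda_e$ with $1\leq e\leq d$. In either case it embeds into a finite power of $\Lambda_d$.

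The map $M\to\prod_rM_r$ is a topological embedding, and hence so is $M\to\prod_rE_r$. The set of radii is countable, so $M$ embeds into $\Lambda_d^\bbN$. Its image is closed because $M$ is complete.
\end{proof}

\begin{prop}\label{prop-lower}
Let $E$ be a Fr\'echet space with a separately continuous $D$-module structure, and let $\varphi:E\to M$ be a continuous $D$-linear map with dense image. Then $E$ has an open lattice $U$ such that
$$\liminf_{n\to\infty}\;\ell(U',U;n)/n^{1+\dim M}>0$$
for every $U'$. In particular, $\fdim E\geq\dim M$.
\end{prop}

\begin{proof}
Choose a radius $r$ at which the degree in Prop.~\ref{prop-basis} equals $\dim M$, and a radius $t>r$. The submodule of $M_t$ generated by $\varphi(E)$ is closed and dense. Hence there are $y_1,\dots,y_k\in E$ whose images generate $M_t$. Apply Prop.~\ref{prop-basis} to these images. The elements $b^\alpha y_i$ with $(\alpha,i)\in S$ lift the unit vectors of $M_r=c_0(S,r)$. They form a bounded subset of $E$, since the $b^\alpha$ are bounded in $D$. Now use Lem.~\ref{lem-est}(ii).
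\end{proof}

\begin{thm}\label{thm-main}
Let $V\neq0$ be an admissible locally analytic representation of a locally $L$-analytic group. Then
$$\dim V=\fdim V'.$$
Moreover, the following are equivalent for $d\in\bbN$:
\begin{itemize}
\item[(i)] $\dim V\leq d$;
\item[(ii)] the Fr\'echet space $V'$ is isomorphic to a closed subspace of $\Lambda_d^\bbN$;
\item[(iii)] there is a continuous linear surjection $\bigoplus_\bbN\Can(\Zp^d,K)\to V$.
\end{itemize}
\end{thm}

\begin{proof}
Prop.~\ref{prop-upper} shows that (i) implies (ii). Condition (ii) implies $\fdim V'\leq d$ by Lemmas \ref{lem-perm} and \ref{lem-reindex}. This in turn implies (i), by Prop.~\ref{prop-lower} with $E=M=V'$. This proves the formula and the equivalence of (i) and (ii).

The direct sum in (iii) is of compact type, with strong dual $\Lambda_d^\bbN$. If (ii) holds, the transpose of the embedding is surjective by the Hahn--Banach theorem, and its target is $V''=V$. Conversely, a surjection as in (iii) is open \cite[Prop. 8.8]{NFA}. Its transpose is then a closed embedding \cite[Prop. 1.2]{ST02b}.
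\end{proof}

\begin{cor}\label{cor-mono}
Let $V\neq0$ be an admissible locally analytic representation of $G$.

{\rm (i)} Let $W$ be an admissible locally analytic representation over $K$ of any other group, possibly with another base field. If the space $V$ is isomorphic to a subquotient of the space $W$, then $\dim V\leq\dim W$.

{\rm (ii)} Let $W$ be a locally analytic representation of an open subgroup of $G$ on a space of compact type, not necessarily admissible. If there is a continuous equivariant injection $V\to W$, then $\dim V\leq\fdim W'$.
\end{cor}

\begin{proof}
In (i), the space $V'$ is a subquotient of $W'$ by \cite[Prop. 1.2]{ST02b}, and Lem.~\ref{lem-perm} applies. In (ii), choose $H$ inside the open subgroup. Then $W'$ is a separately continuous $D$-module \cite[\S3]{ST02b}, and $W'\to V'$ has dense image. So Prop.~\ref{prop-lower} applies.
\end{proof}

Remark: Let $G$ be reductive, let $P$ be a parabolic subgroup and put $d=\dim_LG/P$. The locally analytic induction of a nonzero finite-dimensional representation of $P$ is, as a space, a finite sum of copies of the regular representation of the additive group $o_L^d$. Its dimension is therefore $d$. This recovers the formula in \cite[\S4]{SS}.

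\section{Locally analytic vectors and power series spaces}

In this section $K$ is finite over $\Qp$. We first treat the locally analytic vectors in a Banach representation, and then pass to general strongly admissible representations.

\vskip5pt

Let $L=\Qp$ for the moment, and let $\Pi\neq0$ be an admissible Banach representation of $G$. By \cite{ST02a} we have $\Pi={\rm Hom}_o^{cont}(N,K)$ for a finitely generated $o[[H]]$-module $N$ without $\pi$-torsion. The dual of $\Pi^{an}$ is $M=D\otimes_{o[[H]]}N$ \cite[Thm. 7.1]{ST03}. The dimension of $\Pi$ is defined by the grade of $N[1/p]$, and it equals $\dim\Pi^{an}$ \cite[\S7]{SS}. The ring $o[[H]]$ consists of the series $\sum c_\alpha b^\alpha$ with all $c_\alpha\in o$. Its compact topology is that of coefficientwise convergence.

\begin{thm}\label{thm-banach}
Let $d=\dim\Pi$. If $d=0$, then $\Pi$ is a finite-dimensional vector space. If $d\geq1$, there is an isomorphism of Banach spaces $\Pi\simeq C(\Zp^d,K)$ which restricts to an isomorphism of locally convex spaces
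$$\Pi^{an}\simeq\Can(\Zp^d,K).$$
\end{thm}

\begin{proof}
Write $N=F/R$ with $F=o[[H]]^k=o^J$. Let $f\in F\setminus\pi F$. Among the indices at which $f$ has a unit coefficient, consider those of least weight, and let $\lead(f)$ be the largest of them. Then $\lead_r(f)=\lead(f)$ for all $r$ close to $1$.

By (\ref{eq-lead}) the set $\{\lead(f):f\in R\setminus\pi F\}$ is stable under $\bbN^m$. Let $S$ be its complement. Choose $f_1,\dots,f_l\in R\setminus\pi F$ whose leading indices generate $J\setminus S$. Choose $r_0$ such that $\lead_r(f_j)=\lead(f_j)$ for all $j$ and all radii $r\geq r_0$.

We have $R\cap o^S=0$. Indeed, $N$ has no $\pi$-torsion, so a nonzero element of the intersection could be divided by a power of $\pi$ to lie in $R\setminus\pi F$. Its leading index would then belong to $S$.

Now apply the algorithm of Lem.~\ref{lem-div} to $g\in F$ at a radius $r\geq r_0$. The leading coefficients of the $b^\gamma f_j$ are units, so each step takes place in $F$. The resulting sums converge coefficientwise, and $R$ is closed in $F$. It follows that
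$$F=R\oplus o^S,$$
and that the projection $P:F\to o^S$ satisfies $\|Pg\|_r\leq\|g\|_r$. The map $P$ does not depend on $r$.

Since $F[1/p]$ is dense in $F_r$, the map $P$ extends to a continuous projection $F_r\to c_0(S,r)$. Its kernel is the closure of $R[1/p]$, which is $D_rR$. Thus $M_r=c_0(S,r)$ for all $r\geq r_0$. We obtain compatible isomorphisms
$$N\simeq o^S\qquad\text{and}\qquad M\simeq\Lambda(S).$$
The function $N_S$ is eventually polynomial. By Lem.~\ref{lem-reindex} and Thm.~\ref{thm-main}, its degree is $d$. If $d=0$, then $S$ is finite. Otherwise, the bijection $S\simeq\bbN^d$ of Lem.~\ref{lem-reindex} identifies $N\subset M$ with $o[[\Zp^d]]\subset\Lambda_d$. The theorem follows by duality.
\end{proof}

Let $L$ be arbitrary again. We say that a Fr\'echet space has the {\it three circles property} if it has a continuous norm $\|\cdot\|$ with the following property: for each continuous seminorm $q$ there are a continuous seminorm $q'$ and $0<\theta<1$ such that
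\begin{equation}\label{eq-three}
q(x)\leq\|x\|^{\theta}\,q'(x)^{1-\theta}\quad\text{for all }x.
\end{equation}
This is the condition $(\underline{DN})$ of \cite{Vogt}. It passes to closed subspaces. It holds for $\Lambda(a)$, because $\|x\|_s\leq\|x\|_r^\theta\|x\|_t^{1-\theta}$ when $s=r^\theta t^{1-\theta}$. The next proof adapts the interpolation method of \cite{MH} and \cite{Vogt}.

\begin{prop}\label{prop-three}
Let $M$ be a coadmissible module of dimension $d\geq1$ which is finitely generated over $D$. If $M$ has the three circles property, then $M\simeq\Lambda_d$ as a Fr\'echet space.
\end{prop}

\begin{proof}
Let $x_1,\dots,x_k$ generate $M$. The $o$-module $B=\sum_jo[[H]]x_j$ is compact in $M$ and spans a dense subspace. Replacing $\|\cdot\|$ by an equivalent norm, we may assume that it takes values in $|K|$ and is $\leq1$ on $B$. Let $E$ be the completion of $M$ for this norm, with unit ball $E^\circ$.

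We first construct a basis. Put $B_n=B\cap\pi^nE^\circ$, and let $W_n$ be the image of $\pi^{-n}B_n$ in $E^\circ/\pi E^\circ$. The spaces $W_n$ are finite by compactness, and $W_n\subseteq W_{n+1}$. Choose a basis $(w_i)_{i\in I}$ of their union adapted to this flag. Let $a_i$ be the least $n$ with $w_i\in W_n$, and choose $f_i\in B_{a_i}$ such that $\pi^{-a_i}f_i$ lifts $w_i$. Then $a$ is a weight, and the $f_i$ are orthogonal with $\|f_i\|=|\pi|^{a_i}$.

Modulo $B_{n+1}$, an element of $B_n$ is an $o$-linear combination of the $\pi^{n-a_i}f_i$ with $a_i\leq n$. By successive approximation, every element of $B$ is a convergent sum $\sum c_if_i$ in $E$ with $c_i\in o$. Hence $(f_i)$ is an orthogonal basis of $E$. Its coefficient functionals satisfy
\begin{equation}\label{eq-coeff}
|f_i^*(x)|\leq|\pi|^{-a_i}\|x\|\ \text{ for }x\in E,\qquad|f_i^*(x)|\leq1\ \text{ for }x\in B.
\end{equation}

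Next we show that $M\simeq\Lambda(a)$. Any $q'$ is bounded on $B$, so (\ref{eq-three}) gives $q(f_i)\leq C|\pi|^{\theta a_i}$. Thus $(c_i)\mapsto\sum c_if_i$ is a continuous injection $\Lambda(a)\to M$. By continuity of the action, there are $r<1$ and $C'$ with $\|b^\alpha x_j\|\leq C'r^{|\alpha|}$. For every $0<\eta<1$, the two inequalities (\ref{eq-coeff}) yield
$$|f_i^*(b^\alpha x_j)|\leq\big(C'|\pi|^{-a_i}r^{|\alpha|}\big)^\eta .$$
Any $x\in M$ is a convergent sum $\sum c_{\alpha,j}b^\alpha x_j$, in which $|c_{\alpha,j}|r^{\eta|\alpha|}$ is bounded for every $\eta$. Therefore $|f_i^*(x)|=O(|\pi|^{-\eta a_i})$ for every $\eta$, which means that $(f^*_i(x))\in\Lambda(a)$. The elements $x$ and $\sum f_i^*(x)f_i$ of $M$ have the same image in $E$, so they are equal. Our injection is thus bijective, and it is an isomorphism by the open mapping theorem.

It remains to determine $N_a$. Since $\fdim M=d$, Lem.~\ref{lem-est}(ii) gives $N_a(t)=O(t^d)$. Prop.~\ref{prop-lower}, applied to the identity of $M$, and Lem.~\ref{lem-est}(i) give the opposite estimate. Now apply Lem.~\ref{lem-reindex}.
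\end{proof}

Recall that an admissible $V$ is {\it strongly admissible} if $V'$ is finitely generated over $D$.

\begin{thm}\label{thm-strong}
For a strongly admissible representation $V$ of dimension $d\geq1$, the following conditions on the underlying space are equivalent:
\begin{itemize}
\item[(i)] $V\simeq\Can(\Zp^d,K)$;
\item[(ii)] $V$ is a quotient of $\Can(\Zp^n,K)$ for some $n$;
\item[(iii)] $V'$ has the three circles property.
\end{itemize}
They hold if $V$ is a quotient of $\Pi^{an}$ for an admissible Banach representation $\Pi$.
\end{thm}

\begin{proof}
Clearly (i) implies (ii). If (ii) holds, then $V'$ is a closed subspace of $\Lambda_n$, which gives (iii). Prop.~\ref{prop-three} shows that (iii) implies (i). The last assertion follows from Thm.~\ref{thm-banach}.
\end{proof}

\section{Application to coherent cohomology and Drinfeld's tower}

In this section we apply the main theorem twice. For the group $\Zp^m$ it computes the functional dimension of spaces of sections. For an arbitrary group it converts the result into a statement on representations.

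\vskip5pt

Let $X$ be a separated rigid space of finite dimension over $K$. For affinoid opens $Y\subseteq Y'$ we write $Y\Subset Y'$ if some closed immersion of $Y'$ into a closed unit polydisc maps $Y$ into the open unit polydisc. We call $X$ {\it partially proper} if it has countable admissible affinoid coverings $(Y_j)$ and $(Y'_j)$ with $Y_j\Subset Y_j'$. It is {\it Stein} if it has an admissible affinoid covering $X_1\Subset X_2\Subset\cdots$ such that the maps $\cO(X_{j+1})\to\cO(X_j)$ have dense image. A coherent sheaf $\cF$ on a Stein space has no higher cohomology, and $\cF(X)$ has dense image in each $\cF(X_j)$ \cite{Kiehl}.

Suppose that $X$ is partially proper. The preimages $W_j\subseteq Y_j'$ of the open polydiscs form an admissible covering. Each finite intersection of the $W_j$ is a closed subspace of an open polydisc, and hence is Stein. So $H^i(X,\cF)$ is the cohomology of the \v{C}ech complex of this covering, which is a complex of Fr\'echet spaces. Let $\overline H{}^i(X,\cF)$ be the quotient of the cocycles by the closure of the coboundaries.

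\begin{thm}\label{thm-geom}
Let $\cF\neq0$ be a coherent sheaf on a partially proper space $X$, and put $d=\dim\supp\cF$.

{\rm (i)} We have $\fdim\overline H{}^i(X,\cF)\leq d$ for all $i$. Hence any coadmissible module whose underlying Fr\'echet space is a subquotient of $\overline H{}^i(X,\cF)$ has dimension at most $d$.

{\rm (ii)} If $X$ is Stein, then $\fdim\cF(X)=d$. Hence any coadmissible module with underlying Fr\'echet space $\cF(X)$ has dimension $d$.
\end{thm}

\begin{proof}
Let $W\subseteq X$ be an admissible open which is a closed subspace of the open polydisc of dimension $m$. Then $\cF(W)$ is a coadmissible module over $\Lambda_m$, the distribution algebra of $\Zp^m$. In this case the $D_r$ are regular affinoid algebras, over which grade is the codimension of the support. By Thm.~\ref{thm-main} we get $\fdim\cF(W)\leq d$. The terms of the \v{C}ech complex are countable products of such spaces. So (i) follows from Lem.~\ref{lem-perm} and Thm.~\ref{thm-main}.

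For (ii), choose $j$ such that $X_j\cap\supp\cF$ has dimension $d$. Choose affinoid generators $z_1,\dots,z_m$ of $\cO(X_{j+1})$ which have absolute value $<1$ on $X_j$. These properties are stable under small perturbations, so we may take $z_i\in\cO(X)$. By density there are also $y_1,\dots,y_k\in\cF(X)$ which generate $\cF(X_{j+1})$.

Let $W\subseteq X_{j+1}$ be the locus where all $|z_i|<1$, and put $M=\cF(W)$. Apply Prop.~\ref{prop-basis} to $M$ and the $y_i$, with $r$ close to $1$. We get $M_r=c_0(S,r)$ with $N_S(n)\asymp n^d$. The unit vectors lift to the global sections $z^\alpha y_i$. The norm of such a section in any $\cF(X_l)$ grows at most exponentially in $|\alpha|$. Lem.~\ref{lem-est}(ii) gives $\fdim\cF(X)\geq d$.
\end{proof}

\begin{prop}\label{prop-stein}
Let $K$ be finite over $\Qp$. Let $X$ be a smooth connected Stein space of dimension $d\geq1$, and let $\cF\neq0$ be a vector bundle on $X$. If $\cF(X)$ is the dual of a strongly admissible representation of some group, then $\cF(X)\simeq\Lambda_d$.
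\end{prop}

\begin{proof}
By Thm.~\ref{thm-geom} and Prop.~\ref{prop-three}, it suffices to prove (\ref{eq-three}). We may assume $X_1\neq\emptyset$, and we take for $\|\cdot\|$ a Banach norm of $\cF(X_1)$. The inequality will also show that this is a norm on $\cF(X)$. Each $X_j$ lies in a connected component $Y$ of some $X_l$. Let $Y'$ be the component of $X_{l+1}$ containing $Y$.

The ring $A=\cO(Y')^\circ$ is a normal domain, topologically of finite type over $o$ \cite[6.4.1]{BGR}. It is therefore excellent \cite{Val}. Since $Y\Subset Y'$, the reduction map of $Y'$ sends $Y$ to a finite set of closed points. As $Y$ is connected, this is a single point $\mathfrak m$. The local ring $A_{\mathfrak m}$ is analytically irreducible of dimension $d+1$.

The supremum norms on $X_1$ and on $Y$ are maxima over finitely many Shilov points. Each such point gives a discrete valuation centred at $\mathfrak m$, whose residue field is finitely generated of transcendence degree $d$ over $\kappa$. In other words, these valuations are divisorial. The Izumi--Rees theorem \cite{Rees}, \cite{HS} states that any two divisorial valuations $v,w$ centred at the maximal ideal of an excellent, analytically irreducible local ring satisfy $v\leq Cw$ on that ring, for some constant $C$. So there is $0<\theta<1$ with $|f|_Y\leq|f|_{X_1}^\theta$ for all $f\in A$. By scaling,
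$$|f|_Y\leq|f|_{X_1}^\theta\,\big(|\pi|^{-1}|f|_{Y'}\big)^{1-\theta}\quad\text{for all }f\in\cO(Y').$$
On $Y'$ the sheaf $\cF$ is a direct summand of a free module. Hence the same inequality holds for its sections, up to a constant.
\end{proof}

Now let $\Omega$ be Drinfeld's space of dimension $d\geq1$ over $K$, the complement of the $L$-rational hyperplanes in ${\mathbb P}^d_K$. Let $G\subseteq\GL_{d+1}(L)$ be an open subgroup. Let $\Sigma\to\Omega$ be a finite surjective $G$-equivariant covering, for instance a member of Drinfeld's tower. Let $\cF\neq0$ be an equivariant vector bundle on $\Sigma$.

\begin{cor}\label{cor-drinfeld}
{\rm (i)} Every coadmissible subquotient of $\cF(\Sigma)$ has dimension at most $d$. If $\cF(\Sigma)$ is itself coadmissible, then its dimension is $d$.

{\rm (ii)} If $K$ is finite over $\Qp$, then every nonzero coadmissible subquotient of $\cF(\Sigma)$ has dimension $0$ or $d$.

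{\rm (iii)} If $K$ is finite over $\Qp$ and $\cF\neq0$ is a homogeneous vector bundle on ${\mathbb P}^d$, then $\cF(\Omega)$ has dimension $d$ and is isomorphic to $\Lambda_d$.
\end{cor}

\begin{proof}
The space $\Omega$ is Stein \cite[\S1]{SSt}, and hence so is $\Sigma$. Thus (i) is a case of Thm.~\ref{thm-geom}. By \cite[Thm. 9.9]{SchDIM}, a coadmissible module for $G$ of positive dimension has dimension at least half that of the minimal nilpotent orbit of $\mathfrak{sl}_{d+1}$. This orbit has dimension $2d$, which gives (ii). In (iii), Orlik's filtration \cite{Orlik} exhibits the dual of $\cF(\Omega)$ as a successive extension of strongly admissible representations. So Prop.~\ref{prop-stein} applies.
\end{proof}

Remark: The components of the Lubin--Tate tower of height $d+1$ are finite over an open polydisc of dimension $d$. Hence (i) holds equally for them, with the unit group of the division algebra in place of $\GL_{d+1}(L)$.

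\section{Dimensions in the $p$-adic Langlands correspondence for $\GL_2(\Qp)$}

Let $L=\Qp$ and let $K$ be finite over $\Qp$. Let $\Pi(\rho)$ be the Banach representation of $\GL_2(\Qp)$ attached to an absolutely irreducible two-dimensional Galois representation $\rho$ \cite{Col}, \cite{CDP}. Schmidt and Strauch show that $\dim\Pi(\rho)=1$ for trianguline $\rho$, and ask whether the value $2$ can occur otherwise. It is now known that it cannot, for example by the bound in \cite{DPS}. Our results give a proof which uses only that Colmez's construction involves a single variable. They also identify the space of locally analytic vectors.

\begin{prop}
For every $\rho$ as above, $\dim\Pi(\rho)=1$ and $\Pi(\rho)^{an}\simeq\Can(\Zp,K)$.
\end{prop}

\begin{proof}
By \cite[Ch. V]{Col} and \cite[Ch. VI]{CD}, the dual $M$ of $\Pi(\rho)^{an}$ is a closed subspace of $\Delta\boxtimes{\mathbb P}^1$, for a $(\varphi,\Gamma)$-module $\Delta$ of rank two over the Robba ring $\mathcal R$. The space $\Delta\boxtimes{\mathbb P}^1$ is closed in $\Delta\times\Delta\simeq\mathcal R^4$.

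The ring $\mathcal R$ is a countable increasing union of the Fr\'echet spaces $\cO(Y)$ of open annuli $Y$. By Grothendieck's factorization theorem \cite[Cor. 8.9]{NFA}, the map $M\to\mathcal R^4$ factors continuously through some $\cO(Y)^4$. Its image there is the preimage of a closed subspace, and so is closed. By the open mapping theorem, $M$ is isomorphic to this image. An open annulus is Stein of dimension one, so Thm.~\ref{thm-geom} gives $\dim M\leq1$. Since $\Pi(\rho)$ is an infinite-dimensional vector space, Thm.~\ref{thm-banach} completes the proof.
\end{proof}

\end{document}
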